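\documentclass[reqno]{amsart}
\usepackage{amssymb}

\def\be{\begin{equation}}
\def\ee{\end{equation}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\dist}{\mathop{\mathrm{dist}}}
\newcommand{\var}{\mathop{\mathrm{Var}}}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}

\begin{document}

\title[The Virial Equation of State up to Density $1/C$]{The Virial Equation of State of a Repulsive Gas Holds up to the Optimal Density $1/C$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider a classical gas in $\R^d$ with a repulsive pair potential $\varphi$, and let $C=\int(1-e^{-\varphi})$. We prove that there is no phase transition at any density below $1/C$. The Gibbs measure is unique, and Mayer's series over two-connected graphs continues analytically to the true pressure. The best general bound in the literature is $e/((1+e)C)$, and we show that $1/C$ is optimal in every dimension. The proof rests on two involutions on the proper three-colourings of a graph. We also continue the series along the negative axis to $-1/C$, and to $-\infty$ for finite-range potentials in dimensions one and two.
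\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is Mayer's virial series:
\be P(\rho)=\sum_{n\geq1}c_n\rho^n:=\rho-\sum_{n\geq2}(n-1)\frac{\rho^n}{n!}\sum_{G\in\mathcal{B}[n]}w(G). \label{eq:virial}\ee
Here $\mathcal{B}[n]$ is the set of two-connected graphs on $\{1,\dots,n\}$. The weight $w(G)$ is the integral of $\prod_{\{i,j\}\in E(G)}(e^{-\varphi(x_i-x_j)}-1)$ over $x_2,\dots,x_n\in\R^d$, with $x_1=0$. The inverse temperature is absorbed into the pair potential $\varphi$. We call $\varphi$ \emph{repulsive} if it is even and measurable, takes values in $[0,\infty]$ and satisfies:
\be 0<C:=\int_{\R^d}\big(1-e^{-\varphi(x)}\big)\,\dd x<\infty. \ee
Thus $C=2c_2$. For small $\rho$, the series gives the pressure at density $\rho$. We ask up to which density it is guaranteed to determine the pressure.

Two cases can be summed exactly. The one-particle hard core gas has $C=1$ and $P=-\log(1-\rho)$, while the Tonks gas has $C=2$ and $P=\rho/(1-\rho)$. Tate \cite{T14} explained both formul\ae{} by involutions on two-connected graphs, following Bernardi's treatment of connected graphs \cite{B08}. These models are the extreme cases for the activity expansion. Tate's motivation was to obtain similar control of the virial expansion for general potentials.

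Lebowitz and Penrose \cite{LP64} proved that \eqref{eq:virial} converges to the pressure for $C\rho<0.1447$. Groeneveld \cite{G67} reached $0.2379$; see also \cite{RT15}. More is known if one asks for analyticity along the real axis. Meeron's activity bound \cite{M70} gives $C\rho<1/2$. Michelen and Perkins \cite{MP23} obtained $C\rho<e/(1+e)\approx0.731$, and they point to $C\rho=1$ as a natural barrier in the case of hard spheres.

G\"obel, Jenssen, Michelen, Pappik, Perkins and Schiller \cite{GJ26} have recently given a criterion in terms of the Fourier transform of $1-e^{-\varphi}$. It goes far beyond density $1/C$ for particular potentials, such as hard spheres in high dimension. In terms of $C$ alone, it guarantees only Meeron's range.

This paper determines the exact universal range, which is $C\rho<1$. On the physical axis, therefore, no repulsive gas becomes singular before the one-particle gas does.

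The bounds of \cite{M70,MP23} are proved for the activity $z$ and then converted through $\rho\geq z/(1+Cz)$. No finite bound on $Cz$ can reach $C\rho=1$ in this way. We work with the density directly. Two independent copies of the gas measure the influence of a particle through a cluster of mutually conflicting particles. This device is due to van den Berg and Steif \cite{vdB93,BS94}, and it also underlies the algorithm of Dress and Krauth \cite{DK95}. We add a third copy, which turns a configuration into a proper three-colouring of a graph. Two involutions show that the size of the cluster, less one, is on average at most its number of conflicts with the third copy. By independence, the latter is on average $C\rho$ times the size of the cluster. This bounds the cluster whenever $C\rho<1$.

Section \ref{sec:models} describes the models and Section \ref{sec:results} states the results. The involutions are given in Section \ref{sec:inv}. Section \ref{sec:finite} applies them to a finite gas, and Section \ref{sec:positive} takes the thermodynamic limit. Negative densities are treated in Section \ref{sec:negative} and optimality in Section \ref{sec:optimal}.

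\section{The Models from Statistical Mechanics}
\label{sec:models}

\subsection{The Finite Gas}
Let $(X,\lambda)$ be a finite measure space and let $a:X\times X\to[0,1]$ be symmetric and measurable. One should think of $a=1-e^{-\varphi}$. For a finite list $Y=(y_1,\dots,y_n)$ of points and a function $g$, we write $|Y|=n$ and:
\[ g^Y=\prod_i g(y_i),\qquad W(Y)=\prod_{i<j}\big(1-a(y_i,y_j)\big),\qquad e_Y(x)=\prod_i\big(1-a(x,y_i)\big). \]
A single point is regarded as a list of length one. We abbreviate $\sum_{n\geq0}\frac1{n!}\int\dd\lambda^{\otimes n}$ to $\int\dd Y$. For a bounded measurable $g:X\to\mathbb{C}$, we put:
\be \Xi(g)=\int\dd Y\,g^YW(Y),\qquad R_g(x)=\frac{\Xi(ge_x)}{\Xi(g)}. \ee
Expanding $(g+h)^Y$ gives:
\begin{align}
\Xi(g+h)&=\int\dd Y\,g^YW(Y)\,\Xi(he_Y), \label{eq:split}\\
\frac{\dd}{\dd t}\log\Xi(g+th)\Big|_{t=0}&=\int hR_g\,\dd\lambda=:I(g,h)\qquad\text{if }\Xi(g)\neq0. \label{eq:deriv}
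\end{align}
For $u\geq0$, the \emph{gas with activity $u$} is the random configuration $\omega$ with law $u^YW(Y)\,\dd Y/\Xi(u)$. We have $R_u(x)=\E\,e_\omega(x)\leq1$, and the density of the gas with respect to $\lambda$ is $uR_u$. More generally:
\be \E\sum_{x\in\omega}F(x,\omega)=\int u(x)\,\E\big[e_\omega(x)F(x,\omega\cup x)\big]\,\lambda(\dd x). \label{eq:gnz}\ee
Differentiating along the segment between two kernels $a$ and $a'$, and using $\Xi(ue_xe_y)\leq\Xi(u)$, we find:
\be |\log\Xi_a(u)-\log\Xi_{a'}(u)|\leq\frac12\iint|a-a'|(x,y)\,u(x)u(y)\,\lambda(\dd x)\lambda(\dd y). \label{eq:compare}\ee

\subsection{The Gas in $\R^d$}
For a repulsive $\varphi$, we take $a(x,y)=a(x-y)=1-e^{-\varphi(x-y)}$, Lebesgue measure and activities of bounded support. With $\Lambda_L=[-L/2,L/2)^d$, the pressure is:
\be p(z)=\lim_{L\to\infty}L^{-d}\log\Xi(z1_{\Lambda_L}),\qquad z\geq0. \ee
The limit exists by subadditivity and is convex in $\log z$. Its one-sided derivatives in $\log z$ are the densities $\rho_-(z)\leq\rho_+(z)\leq z$. We write $\rho(z)$ when they agree. Near $z=0$, the pressure is given by the convergent series over connected graphs, and Mayer's second theorem states that $p(z)=P(\rho(z))$; see \cite{R69,T14}.

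A \emph{Gibbs measure} at activity $z$ is a law on locally finite configurations $\omega$ with the following property. For every cube $\Lambda$, given $\omega\setminus\Lambda$, the particles in $\Lambda$ form the gas with activity $ze_{\omega\setminus\Lambda}1_\Lambda$. Equivalently, \eqref{eq:gnz} holds on $\R^d$ with $u=z$. Gibbs measures exist for every $z$, and their $n$-point correlation functions are at most $z^n$; see \cite[Section 2.1 and Appendix B]{J19}.

\section{Results}
\label{sec:results}

\begin{theorem}[The range of the virial equation of state]
\label{thm:main}
Let $\varphi$ be a repulsive potential on $\R^d$. There is a $z_*\in(0,\infty]$ such that:
\begin{itemize}
\item[i)] The pressure $p$ is analytic on $[0,z_*)$, and $\rho(z)$ is an increasing bijection from $[0,z_*)$ onto $[0,1/C)$.
\item[ii)] The Gibbs measure is unique for every $z\in[0,z_*)$.
\item[iii)] The sum $P$ of \eqref{eq:virial} continues analytically along $[0,1/C)$. There it equals the pressure, that is $P(\rho(z))=p(z)$, and it satisfies:
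\be 1-C\rho\leq P'(\rho)\leq\frac1{1-C\rho}. \label{eq:slope}\ee
\end{itemize}
\end{theorem}

No assumption is made on the range or the regularity of $\varphi$. The upper bound in \eqref{eq:slope} is an equality for the one-particle gas.

Mittag-Leffler's method sums a power series at every point to which it can be continued along a ray from the origin \cite[Theorem 32]{H49}. The two-connected graphs therefore give the pressure by an explicit formula:
\be p(z)=\lim_{\alpha\downarrow0}\sum_{n\geq1}\frac{c_n\,\rho(z)^n}{\Gamma(1+\alpha n)},\qquad 0\leq z<z_*. \ee

\begin{theorem}[Optimality]
\label{thm:optimal}
For every $d\geq1$ and every $c>1$, there are a repulsive potential on $\R^d$ and an activity $z$ with $C\rho_-(z)<c$ at which the Gibbs measure is not unique.
\end{theorem}

\begin{theorem}[Negative densities]
\label{thm:negative}
For every repulsive potential, $P$ continues analytically along $(-1/C,0]$. If $d\leq2$ and $\varphi$ has bounded support, then $P$ continues analytically along $(-\infty,0]$. In this case $\rho(z)\to-\infty$ as $z\downarrow-t_c$, where $t_c$ is the radius of convergence of the activity expansion.
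\end{theorem}

The divergence in two dimensions is predicted by the identification of the singularity at $-t_c$ with the Yang--Lee edge \cite{LF95}, whose exponent in the plane is $-1/6$ \cite{C85}.

Theorem \ref{thm:main} is derived from a statement about an arbitrary finite gas, which need not be homogeneous. Its hypothesis is that every point conflicts, on average, with fewer than one particle.

\begin{theorem}[A density criterion for the absence of zeros]
\label{thm:zeros}
For every $\kappa\in(0,1)$ there is a $\delta>0$, depending only on $\kappa$, with the following property. Suppose that $(X,\lambda,a)$ satisfies:
\be \int a(x,y)R_1(y)\,\lambda(\dd y)\leq\kappa\qquad\text{for all }x\in X. \label{eq:kappa}\ee
Then $\Xi(g)\neq0$ and $\sup_x|R_g(x)|\leq2$ whenever $\sup_x\dist(g(x),[0,1])\leq\delta$.
\end{theorem}

\begin{remark}[Lack of monotonicity]
The hypothesis concerns the activity $1$ only, whereas the conclusion covers all smaller activities and hence all boundary conditions. This is not automatic, since lowering the activity in one place can raise the density in another. The set $F$ in the next theorem deals with this difficulty.
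\end{remark}

Let $H$ be a finite graph, $o$ a vertex and $F$ a set of vertices not containing $o$. We denote by $\Omega(H,o,F)$ the set of proper colourings $\sigma:V(H)\to\{1,2,3\}$ with $\sigma(o)=1$ and $\sigma=3$ on $F$. An \emph{$\{i,j\}$-chain}, or Kempe chain, is a connected component of the subgraph induced by the colours $i$ and $j$. Let $K(\sigma)$ be the vertex set of the $\{1,2\}$-chain containing $o$. Let $\partial K(\sigma)$ be the set of edges with exactly one endpoint in $K(\sigma)$.

\begin{theorem}[The combinatorial inequality]
\label{thm:kempe}
For every $H$, $o$ and $F$:
\be \sum_{\sigma\in\Omega(H,o,F)}\big(|K(\sigma)|-1\big)\leq\sum_{\sigma\in\Omega(H,o,F)}|\partial K(\sigma)|. \ee
\end{theorem}

\section{The Two Involutions - Proof of Theorem \ref{thm:kempe}}
\label{sec:inv}

Write $\Omega=\Omega(H,o,F)$ and fix an order on the edges of $H$. Given $\sigma\in\Omega$, we explore $K=K(\sigma)$ one vertex at a time.

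At time $0$, the vertex $o$ and the vertices of $F$ count as examined. At each later step, we take the first edge joining an examined vertex of colour $1$ or $2$ to an unexamined vertex $v$. We examine $v$ and call the other endpoint its \emph{parent}. We say that $v$ is \emph{rejected} if it has colour $3$ and \emph{accepted} otherwise. We stop when no such edge remains. The accepted vertices are exactly those of $K\setminus\{o\}$. Vertices that are never examined count as later than all others.

\begin{definition}[Free and blocked vertices]
Let $v$ have a parent of colour $i\in\{1,2\}$, so that $v$ has colour $3-i$ or $3$. The \emph{chain of $v$} is the $\{3-i,3\}$-chain containing $v$. We call $v$ \emph{blocked} if its chain contains a vertex examined earlier than $v$, and \emph{free} otherwise. An edge is \emph{marked} if it joins a free rejected vertex to its parent.
\end{definition}

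Let $f(\sigma)$ and $b(\sigma)$ be the numbers of accepted vertices that are free and blocked respectively. Let $m(\sigma)$ be the number of marked edges, which is also the number of free rejected vertices. Thus $|K(\sigma)|-1=f(\sigma)+b(\sigma)$.

\begin{lemma}[The first involution]
\label{lem:first}
We have $\sum_\sigma f(\sigma)=\sum_\sigma m(\sigma)$.
\end{lemma}
\begin{proof}
Given a pair $(\sigma,v)$ with $v$ free, exchange the two colours on the chain of $v$. The colouring remains proper. No vertex examined before $v$ changes colour, and this includes $o$ and $F$. The new colouring is therefore in $\Omega$, and it examines $v$ at the same time and with the same parent. The chain of $v$ is unchanged, so $v$ is still free. This is an involution on such pairs, and it exchanges acceptance with rejection.
\end{proof}

To pay for the blocked vertices, we use a second involution. Let $\sigma^*$ be obtained from $\sigma$ by exchanging the colours $1$ and $2$ everywhere outside $K$. All neighbours of $K$ outside $K$ have colour $3$. Hence $\sigma^*\in\Omega$, and $\sigma^*$ has the same $K$ and the same exploration as $\sigma$. Which vertices are free may change.

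\begin{lemma}[The second involution]
\label{lem:second}
For every $\sigma\in\Omega$, we have $b(\sigma)\leq|\partial K(\sigma)|-m(\sigma^*)$.
\end{lemma}
\begin{proof}
Let $j\in\{1,2\}$ and let $\Gamma$ be a $\{j,3\}$-chain of $\sigma$ containing $k\geq1$ vertices of $K$. These $k$ vertices have colour $j$, and $\Gamma$ is the chain of each of them other than $o$. Let $v_0$ be the earliest of them. Let $\Gamma_1,\dots,\Gamma_n$ be the components of $\Gamma\setminus K$.

The edges of $\partial K$ at these $k$ vertices are exactly the edges between $\Gamma\cap K$ and $\Gamma\setminus K$. Since $\Gamma$ is connected and $\Gamma\cap K$ spans no edge, there are at least $k+n-1$ of them.

Suppose that such an edge $\{v,r\}$, with $v\in K$ and $r\in\Gamma_s$, is marked in $\sigma^*$. The parent $v$ has colour $j$, so the chain of $r$ in $\sigma^*$ uses the colours $3-j$ and $3$. These are the colours that $\Gamma_s$ carries in $\sigma^*$, so the chain contains $\Gamma_s$. As $r$ is free in $\sigma^*$, it is the earliest vertex of $\Gamma_s$. It is also later than its parent $v$. We draw two conclusions:
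\begin{itemize}
\item[i)] Each $\Gamma_s$ meets at most one of our edges that is marked in $\sigma^*$.
\item[ii)] If it meets one, then all its vertices are later than $v_0$.
\end{itemize}

By i), at least $k-1$ of our edges are unmarked in $\sigma^*$. If $v_0$ is a blocked vertex of $\sigma$, then some $\Gamma_s$ contains a vertex earlier than $v_0$. In that case, by ii), at least $k$ of our edges are unmarked in $\sigma^*$. In both cases, the unmarked edges are at least as many as the vertices of $\Gamma\cap K$ that are blocked in $\sigma$.

Each vertex of $K$ belongs to exactly one such $\Gamma$. Summing over $j$ and $\Gamma$ proves the lemma.
\end{proof}

Since $\sigma\mapsto\sigma^*$ is a bijection of $\Omega$, the two lemmas give:
\[ \sum_\sigma\big(f(\sigma)+b(\sigma)\big)\leq\sum_\sigma\big(m(\sigma)+|\partial K(\sigma)|-m(\sigma^*)\big)=\sum_\sigma|\partial K(\sigma)|. \]
This proves Theorem \ref{thm:kempe}.

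\section{The Finite Gas - Proof of Theorem \ref{thm:zeros}}
\label{sec:finite}

We assume \eqref{eq:kappa} throughout this section and put $M=1/(1-\kappa)$. Since $e_\omega(x)\geq1-\sum_{y\in\omega}a(x,y)$, we have $R_1\geq1-\kappa$. Inserting this into \eqref{eq:kappa} gives $\int a(x,y)\lambda(\dd y)\leq M$, and so:
\be \int(1-e_Y)\,\dd\lambda\leq M|Y|. \label{eq:excluded}\ee

\subsection{Three Copies of the Gas}
Fix $x\in X$ and put $Y_0=(x)$. For lists $Y_1,Y_2,\dots$ and a function $g$, we write $g_0=g$ and $g_k=ge_{Y_0}\cdots e_{Y_{k-1}}$. When the denominators do not vanish, we define:
\begin{align}
q_g(Y,Y')&=g^{Y'}(1-e_Y)^{Y'}W(Y')\,\frac{\Xi(ge_Ye_{Y'})}{\Xi(g)},\\
Q_g(Y_1,\dots,Y_r)&=\prod_{k=0}^{r-1}q_{g_k}(Y_k,Y_{k+1}).
\end{align}
For a measurable $u:X\to[0,1]$, let $m_0=1$ and $m_r=\int|Y_r|\,Q_u\,\dd Y_1\cdots\dd Y_r$. These numbers depend on $u$ and $x$.

\begin{proposition}[The cluster bound]
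\label{prop:cluster}
For every such $u$ and every $x$, we have $\sum_{r\geq0}m_r\leq M$.
\end{proposition}
\begin{proof}
Consider the following data:
\begin{itemize}
\item a list $Y=(y_1,\dots,y_n)$, to which we adjoin $y_0=x$;
\item a graph $H$ on $\{0,\dots,n\}$ and a set $F\subseteq\{1,\dots,n\}$;
\item a colouring $\sigma\in\Omega(H,0,F)$.
\end{itemize}
We give these data the weight:
\[ \dd Y\prod_{\{i,j\}\in E(H)}a(y_i,y_j)\prod_{\{i,j\}\notin E(H)}\big(1-a(y_i,y_j)\big)\prod_{i\in F}\big(1-u(y_i)\big)\prod_{i\notin F,\,i\geq1}u(y_i), \]
and normalise to a probability measure. All moments of $n$ are finite. The weight does not depend on $\sigma$, so Theorem \ref{thm:kempe} gives:
\be \E|K|-1\leq\E|\partial K|. \label{eq:meankempe}\ee

Now sum over $F$, which may be any subset of $\sigma^{-1}(3)$. This removes the factors $u$ from the points of colour $3$. Since $\sigma$ is proper, each colour class carries its factor $W$. Leaving out $y_0$, the three colour classes are therefore independent gases with activities $ue_x$, $u$ and $1$. Given these, each pair of points $y,y'$ with different colours is an edge independently with probability $a(y,y')$.

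The set $K$ is determined by the first two classes and the edges between them. The edges of $\partial K$ are the edges from $K$ to the third class, which has density $R_1$. By \eqref{eq:kappa}, we obtain $\E|\partial K|\leq\kappa\,\E|K|$. Together with \eqref{eq:meankempe}, this gives $\E|K|\leq M$.

It remains to see that $Q_u$ is the joint density of $Y_1,\dots,Y_r$, where $Y_k$ lists the points at distance $k$ from $y_0$ within $K$. The points of $Y_k$ have no edges among themselves and none to $Y_0,\dots,Y_{k-2}$. Each has at least one edge to $Y_{k-1}$. They therefore contribute $u_{k-1}^{Y_k}(1-e_{Y_{k-1}})^{Y_k}W(Y_k)$.

The remaining points of colours $1$ and $2$ have no edges to $Y_0,\dots,Y_{r-1}$, and those with the colour of $Y_r$ have none to $Y_r$ either. They contribute $\Xi(u_r)\Xi(u_{r+1})$. The normalisation is $\Xi(u_0)\Xi(u_1)$. The ratios in $Q_u$ telescope to the same quotient. Hence $\sum_rm_r=\E|K|$.
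\end{proof}

\subsection{The Influence of a Particle}
We measure the influence of the particles of a list $Y$ by:
\be J(g,h;Y)=I(g,h)-I(ge_Y,he_Y). \ee
By \eqref{eq:deriv}, we have:
\be \frac{\dd}{\dd t}R_{g+th}(x)=-R_{g+th}(x)\,J(g+th,h;x). \label{eq:Rprime}\ee

\begin{lemma}
\label{lem:recursion}
Suppose that $\Xi(ge_Y)\neq0$ and $|R_{ge_Y}|\leq2$ for every list $Y$, including the empty one. Then, for every $r\geq1$:
\be J(g,h;x)=\sum_{k=0}^{r-1}(-1)^k\int I\big(g_k,h_k(1-e_{Y_k})\big)\,Q_g+(-1)^r\int J(g_r,h_r;Y_r)\,Q_g. \label{eq:iterate}\ee
The integrals are over $Y_1,\dots,Y_k$ and over $Y_1,\dots,Y_r$ respectively.
\end{lemma}
\begin{proof}
Apply \eqref{eq:split} to the two functions $g(1-e_Y)$ and $(g+th)e_Y$. The value at $t=0$ and the derivative at $t=0$ give:
\[ \int\dd Y'\,q_g(Y,Y')=1,\qquad I(g,he_Y)=\int\dd Y'\,q_g(Y,Y')\,I(ge_Ye_{Y'},he_Ye_{Y'}). \]
Since $I$ is linear in its second argument, it follows that:
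\[ J(g,h;Y)=I\big(g,h(1-e_Y)\big)-\int\dd Y'\,q_g(Y,Y')\,J(ge_Y,he_Y;Y'). \]
We iterate this $r$ times. The integrands grow at most exponentially in the lengths of the lists, so all the integrals converge absolutely.
\end{proof}

\begin{corollary}
\label{cor:variance}
In the gas with activity $u\leq1$, the number of particles $N$ satisfies $\var N\leq M\,\E N$.
\end{corollary}
\begin{proof}
Differentiating \eqref{eq:split} for the functions $(1+t)u(1-e_Y)$ and $ue_Y$ gives $I(u,u(1-e_Y))=\int\dd Y'\,|Y'|\,q_u(Y,Y')$. For $g=h=u$, the $k$th integral in the sum in \eqref{eq:iterate} is therefore $m_{k+1}$. The last integral is at most $\lambda(X)m_r$ in modulus, which tends to zero. Hence $|J(u,u;x)|\leq M-1$. Finally:
\[ \var N=\frac{\dd}{\dd t}\int(1+t)uR_{u+tu}\,\dd\lambda\,\Big|_{t=0}=\int uR_u\big(1-J(u,u;\cdot)\big)\,\dd\lambda\leq M\,\E N. \qedhere \]
\end{proof}

\subsection{Complex Activities}
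We pass to complex activities by a continuity argument, as in \cite{MP23}. Stopping at a distance chosen by the pigeonhole principle is an idea used in \cite{CF24}. For spin systems on graphs, Shao and Shi \cite{SS26} derive the absence of zeros from a bound on couplings.

We fix the following constants, which depend only on $\kappa$:
\[ \ell=\lceil4M\rceil,\qquad s_0=128,\qquad s_{j+1}=128e^{Ms_j}, \]
\[ \varepsilon=\frac1{4\ell s_\ell},\qquad T_0=4M(M+1),\qquad\delta=\frac{\varepsilon}{4T_0}. \]
A \emph{pair} $(u,h)$ consists of measurable functions $u:X\to[0,1]$ and $h:X\to\mathbb{C}$ with $|h|\leq1$. If $(u,h)$ is a pair, then so is $(ue_Y,he_Y)$.

We call $t\in[0,\delta]$ \emph{good} if $\Xi(u+th)\neq0$ and $\sup_x|R_{u+th}(x)-R_u(x)|\leq\varepsilon$ for every pair. In that case $|R_{u+th}|\leq2$. The value $0$ is good. By rescaling $h$, every value below a good value is good.

\begin{lemma}
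\label{lem:bootstrap}
If $t$ is good, then $|J(u+th,h;x)|\leq T_0$ for every pair and every $x$.
\end{lemma}
\begin{proof}
Let $T$ be the supremum of these quantities. It is at most $4\lambda(X)$, so it is finite. Fix a pair and a point $x$, and put $g=u+th$. Inserting the points of $Y_r$ one at a time gives $|J(g_r,h_r;Y_r)|\leq T|Y_r|$. By \eqref{eq:excluded}, we also have $|I(g_k,h_k(1-e_{Y_k}))|\leq2M|Y_k|$.

We next compare $Q_g$ with $Q_u$ for $r\leq\ell$. Let $n=|Y_0|+\dots+|Y_r|$. Write each ratio $\Xi(g_{k+2})/\Xi(g_k)$ as a product of $|Y_k|+|Y_{k+1}|$ ratios of the form $R_{ge_Y}(y)$. Apart from the factors $W(Y_k)$ and $(1-e_{Y_{k-1}})^{Y_k}$, the product $Q_g$ then has at most $3n$ factors. Each has modulus at most $2$ and lies within $\varepsilon$ of the corresponding factor of $Q_u$. Since $|Y_r|\cdot3n\cdot2^{3n}\leq128^n$, we obtain:
\[ |Y_r|\,|Q_g-Q_u|\leq\varepsilon\,128^n\prod_{k=1}^r(1-e_{Y_{k-1}})^{Y_k}. \]
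By \eqref{eq:excluded}, we have $\int\dd Y'\,s^{|Y'|}(1-e_Y)^{Y'}\leq e^{Ms|Y|}$. Integrating over $Y_r,\dots,Y_1$ in this order gives:
\be \int|Y_r|\,|Q_g|\leq m_r+\varepsilon s_r\leq m_r+\frac1{4\ell}. \ee

By Proposition \ref{prop:cluster}, some $r\in\{1,\dots,\ell\}$ has $m_r\leq1/4$. For this $r$, Lemma \ref{lem:recursion} yields:
\[ |J(g,h;x)|\leq2M\sum_{k<r}\Big(m_k+\frac1{4\ell}\Big)+T\Big(\frac14+\frac1{4\ell}\Big)\leq2M(M+1)+\frac T2. \]
Taking the supremum gives $T\leq T_0$.
\end{proof}

Let $t$ be good. Integrating \eqref{eq:Rprime} and \eqref{eq:deriv} from $0$ to $t$, we find that for every pair:
\[ \sup_x|R_{u+th}(x)-R_u(x)|\leq2T_0t\leq\frac\varepsilon2,\qquad|\Xi(u+th)|\geq e^{-2\lambda(X)}. \]
The function $t\mapsto\Xi(u+th)$ is bounded and Lipschitz on $[0,\delta]$, uniformly over all pairs. The two bounds therefore show that the good values form an open and closed subset of $[0,\delta]$. Hence $\delta$ is good. Every $g$ in Theorem \ref{thm:zeros} has the form $u+\delta h$, so the theorem is proved.

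\section{The Thermodynamic Limit - Proof of Theorem \ref{thm:main}}
\label{sec:positive}

The density in a box may exceed the bulk density near the walls. We therefore verify \eqref{eq:kappa} on a torus.

\begin{lemma}
\label{lem:torus}
Suppose that $z>0$ and $C\rho_+(z)<\kappa<1$. With $\delta=\delta(\kappa)$, put $D=\{\zeta\in\mathbb{C}:\dist(\zeta,[0,z])<\delta z\}$. Then $\Xi(g)\neq0$ and $|R_g|\leq2$ for every measurable $g:\R^d\to D$ of bounded support. Moreover, $p$ extends analytically to $D$ and $(1-\kappa)z\leq\rho(z)$.
\end{lemma}
\begin{proof}
Let $a_L$ be the $L\mathbb{Z}^d$-periodic extension of $a(x)1_{\{|x|_\infty<L/2\}}$. Consider the gas on $\Lambda_L$ with kernel $a_L(x-y)$ and activity $z$. Since $a$ is integrable:
\[ \iint_{\Lambda_L^2}|a_L-a|(x-y)\,\dd x\,\dd y\leq L^d\int_{|x|_\infty\geq L/2}a(x)\,\dd x+\int_{\Lambda_L}\int_{\Lambda_L^c}a(x-y)\,\dd y\,\dd x=o(L^d). \]
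By \eqref{eq:compare}, the pressures of these periodic gases converge to $p$. Their densities $\rho_L$ are constant in space, and convexity gives $\limsup\rho_L\leq\rho_+(z)$.

As $\int_{\Lambda_L}a_L\leq C$, condition \eqref{eq:kappa} holds with $\lambda=z\,\dd x$ for all large $L$. In particular, $\rho_L\geq(1-\kappa)z$. On any fixed bounded set, $a_L(x-y)=a(x-y)$ for large $L$. The first claim thus follows from Theorem \ref{thm:zeros}.

The set $D$ is convex and contains $0$. By \eqref{eq:deriv}, the analytic functions $L^{-d}\log\Xi(\zeta1_{\Lambda_L})$ are bounded by $2|\zeta|$ on $D$. By Vitali's theorem they converge on $D$, together with their derivatives.
\end{proof}

\subsection{The Pressure and the Density}
Let $z_*=\sup\{z>0:C\rho_+(z)<1\}$, which is at least $1/C$. By Lemma \ref{lem:torus}, $p$ is analytic on $[0,z_*)$.

We claim that $C\rho(z)\to1$ as $z\uparrow z_*$. Otherwise a single $\kappa<1$ would serve for all $z<z_*$. The bound $(1-\kappa)z\leq\rho(z)$ would make $z_*$ finite. The set $D$ would contain $z_*$ for $z$ close to $z_*$. Then $\rho$ would be continuous near $z_*$ with $C\rho(z_*)<1$, contrary to the definition of $z_*$.

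Fix $z\in(0,z_*)$. The quantity $z\rho'(z)/\rho(z)$ is the limit of $\var N/\E N$ in the boxes $\Lambda_L$. Each box is a subsystem of a large torus, so Corollary \ref{cor:variance} bounds this ratio above by $1/(1-\kappa)$.

The lower bound is Ginibre's inequality \cite{Gi67}, whose proof we recall. Put $V=N-z\int_{\Lambda_L}e_\omega(y)\,\dd y$. By \eqref{eq:gnz}, for any $F$ of polynomial growth in $N$:
\[ \E[FV]=z\int_{\Lambda_L}\E\big[e_\omega(x)\big(F(\omega\cup x)-F(\omega)\big)\big]\,\dd x. \]
The choices $F=1$, $N$ and $V$ give $\E V=0$, $\E[NV]=\E N$ and $\E V^2\leq(1+Cz)\E N$. By the Cauchy--Schwarz inequality, $\var N\geq\E N/(1+Cz)$.

We now let $\kappa\downarrow C\rho(z)$. Lemma \ref{lem:torus} gives $1+Cz\leq1/(1-C\rho)$, and so:
\be 1-C\rho\leq\frac{z\rho'(z)}{\rho(z)}\leq\frac1{1-C\rho}. \ee
Together with $\rho'(0)=1$, this shows that $\rho$ has an analytic inverse $z(\rho)$ on $[0,1/C)$. The function $p(z(\rho))$ is analytic there and agrees with $P$ near $0$. Its derivative is $\rho/(z\rho')$. This proves i) and iii).

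\subsection{Uniqueness}
Let $\nu$ be a Gibbs measure at an activity $z\in(0,z_*)$. Let $v:\R^d\to[0,1]$ be measurable with bounded support. Put $u_L=e_{\omega\setminus\Lambda_L}1_{\Lambda_L}$ and:
\[ \Phi_L(\zeta)=\log\Xi\big(\zeta u_L(1-v)\big)-\log\Xi(\zeta u_L),\qquad\zeta\in D. \]
For large $L$, the Gibbs property gives $\E_\nu(1-v)^\omega=\E_\nu e^{\Phi_L(z)}$. By Lemma \ref{lem:torus} and \eqref{eq:deriv}, $\Phi_L$ is analytic and $|\Phi_L(\zeta)|\leq2|\zeta|\int v$.

The functions $u_L$ increase with $L$. For $x\in\Lambda_L$, we have $\E_\nu(1-u_L(x))\leq z\int_{\Lambda_L^c}a(x-y)\,\dd y$, which tends to zero. Hence, almost surely, $u_L\to1$ almost everywhere.

For a list $Y$ of length $n$, let $\phi(Y)$ be the sum of $\prod_{\{i,j\}\in E(G)}(-a(y_i-y_j))$ over the connected graphs $G$ on $\{1,\dots,n\}$. The $n$th Taylor coefficient of $\Phi_L$ at $0$ is:
\[ \frac1{n!}\int\phi(Y)\,u_L^Y\big((1-v)^Y-1\big)\,\dd y_1\cdots\dd y_n. \]
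The integrand is dominated by the integrable function $|\phi(Y)|\sum_iv(y_i)$. Each coefficient therefore converges almost surely to a limit that depends on neither $\omega$ nor $\nu$. By Vitali's theorem, the same is true of $\Phi_L(z)$. Thus $\E_\nu(1-v)^\omega$ does not depend on $\nu$. These expectations determine $\nu$, which proves ii).

\section{Negative Densities - Proof of Theorem \ref{thm:negative}}
\label{sec:negative}

For a repulsive potential, $(-1)^{|Y|-1}\phi(Y)\geq0$. This follows from Penrose's partition scheme \cite{P67}; see \cite[Section 7]{T14}. For a bounded measurable $g\geq0$ on $\R^d$, we define:
\be U_g(x)=\int\dd Y\,|\phi(x,Y)|\,g^Y\in[1,\infty]. \ee
This is the power series of $R_{-g}(x)$, and it is increasing in $g$.

For constant $t<t_c$, we have $-\rho(-t)=tU_t(0)$. Hence $\rho'\geq1$ on $(-t_c,0]$, and $P$ continues analytically along $(-\rho_c,0]$, where $\rho_c=\lim_{t\uparrow t_c}tU_t(0)$. We may suppose that $\rho_c<\infty$. Then $t_c<\infty$, and $U_g\leq A:=\rho_c/t_c$ for all $g\leq t_c$.

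Write $g_{x,s}(y)=g(y)(1-sa(x-y))$. We use a form of the interpolation identities of \cite{M70,MP23}:
\be U_g(x)=\exp\int_0^1\dd s\int a(x-y)\,g(y)\,U_{g_{x,s}}(y)\,\dd y. \label{eq:negrec}\ee
For small $g$ of bounded support, this is \eqref{eq:deriv} integrated along $s\mapsto-g_{x,s}$. It is therefore an identity between power series with non-negative terms. By monotone convergence it holds for all $g\geq0$.

\begin{lemma}[Supersolutions]
\label{lem:super}
Suppose that $V_g(x)\geq1$ is defined and uniformly bounded for $0\leq g\leq t$, and that it satisfies \eqref{eq:negrec} with $\geq$ in place of equality. Then $t\leq t_c$.
\end{lemma}
\begin{proof}
Let $U^{(n)}$ be the sum of the terms of $U$ of degree at most $n$ in $g$. By \eqref{eq:negrec}, $U^{(n)}_g(x)$ is at most the right-hand side evaluated at $U^{(n-1)}$. Starting from $U^{(0)}=1$, induction gives $U^{(n)}\leq V$. Hence $U_t(0)<\infty$.
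\end{proof}

\subsection{All Dimensions}
Suppose that $C\rho_c<1$. Choose $\gamma>0$ and then $\epsilon>0$ so small that $(e^{\gamma+\epsilon}-1)C\rho_c\leq\gamma$. For $g\leq t_ce^\epsilon$, put $V_g=e^\gamma U_{ge^{-\epsilon}}$.

By \eqref{eq:negrec}, we have $\log U_{ge^{-\epsilon}}\leq C\rho_c$. The exponent in \eqref{eq:negrec}, evaluated at $V$, is then:
\[ e^{\gamma+\epsilon}\log U_{ge^{-\epsilon}}(x)\leq\gamma+\log U_{ge^{-\epsilon}}(x)=\log V_g(x). \]
This contradicts Lemma \ref{lem:super}. Hence $\rho_c\geq1/C$.

\subsection{Dimensions One and Two}
Now let $d\leq2$ and let $a(x)=0$ for $|x|>r_0$. We derive a contradiction from $\rho_c<\infty$. The idea is to raise the activity locally and then to spread the increase with a slowly varying weight, as in arguments of Mermin--Wagner type.

For $0\leq g'\leq t_c$ of bounded support, the series $U_{g'}$ converges. Hence $\Xi(-g')=\exp(-\int_0^1\dd s\int g'U_{sg'})>0$ and $R_{-g'}=U_{g'}\leq A$. Let $g''\geq0$ have bounded support and satisfy $A\int g''\leq1/4$. By \eqref{eq:split}:
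\be \Big|\frac{\Xi(-g'-g'')}{\Xi(-g')}-1\Big|\leq e^{1/4}-1<\frac13. \label{eq:bump}\ee

Let $h$ be a positive multiple of the indicator function of the unit ball, so small that $At_c\int(e^h-1)\leq1/4$. Any $g$ of bounded support with $0\leq g\leq t_ce^h$ can be split as $g'+g''$ in this way. Applying \eqref{eq:bump} to $g'+g''$ and to $g'e_x+g''e_x$ gives $\Xi(-g)>0$ and $R_{-g}(x)\leq2A$.

In particular, $s\mapsto R_{-sg}(x)$ is analytic near $[0,1]$. Its Taylor coefficients are non-negative, so Pringsheim's theorem gives $U_g=R_{-g}\leq2A$. By monotone convergence and translation invariance, $U_g\leq2A$ whenever $g\leq t_ce^{h_b}$, where $h_b=h(\cdot-b)$ and $b\in\R^d$.

Let $\pi$ be a positive, even probability density and let $\epsilon>0$. For $g\leq t_ce^\epsilon$, we define:
\[ \log V_g(x)=\int\pi(x-b)\log U_{ge^{h_b-\epsilon}}(x)\,\dd b. \]
Then $1\leq V\leq2A$. By \eqref{eq:negrec}:
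\[ \log V_g(x)=\int_0^1\dd s\int a(x-y)g(y)\Big[\int\pi(x-b)\,e^{h(y-b)-\epsilon}\,U_{g_{x,s}e^{h_b-\epsilon}}(y)\,\dd b\Big]\dd y. \]
Jensen's inequality for the probability measure $\pi(y-b)\,\dd b$ bounds the bracket below by $V_{g_{x,s}}(y)\exp(\int\pi h-\epsilon-S(x-y))$. Here, since $\pi$ is even:
\[ S(v)=\int\pi(y)\log\frac{\pi(y)}{\pi(y+v)}\,\dd y=\frac12\int\big(\pi(y)-\pi(y+v)\big)\log\frac{\pi(y)}{\pi(y+v)}\,\dd y. \]
If $\int\pi h>\sup_{|v|\leq r_0}S(v)$, then $V$ contradicts Lemma \ref{lem:super} for small $\epsilon$.

Take $\pi(y)=Z^{-1}(1+|y|)^{-\alpha}e^{-\gamma|y|}$, where $\alpha,\gamma\in(0,1/2]$ and $Z$ is the normalisation. For $|v|\leq r_0$ and $d\leq2$, with constants depending only on $r_0$:
\[ ZS(v)\leq\mathrm{const}\int(1+|y|)^{-\alpha}e^{-\gamma|y|}\Big(\frac{\alpha^2}{(1+|y|)^2}+\gamma^2\Big)\dd y\leq\mathrm{const}\,(\alpha+\gamma^\alpha). \]
On the other hand, $Z\int\pi h\geq e^{-1}\int h$. Choosing first $\alpha$ and then $\gamma$ small gives the required inequality. Hence $\rho_c=\infty$, and Theorem \ref{thm:negative} is proved.

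\section{A Phase Transition - Proof of Theorem \ref{thm:optimal}}
\label{sec:optimal}

We find the potential by a variational argument, in the manner of Israel \cite{I75}. Let $\Pi(\varphi,\mu)$ be the pressure of an even, non-negative $\varphi\in L^1(\R^d)$ at $z=e^\mu$. This function is jointly convex, and it is continuous by \eqref{eq:compare}. We need a standard consequence of uniqueness.

\begin{lemma}
\label{lem:tangent}
Suppose that $\nu$ is the only Gibbs measure for $(\varphi,\mu)$. Then $\nu$ is translation invariant and mixing. Let $\rho$ be its density and $\rho_2(x)$ its two-point function at separation $x$. For every even, non-negative $\psi\in L^1$ and every $\xi\in\R$:
\be \frac{\dd}{\dd t}\Pi\big(\varphi+t(\psi-\varphi),\mu+t\xi\big)\Big|_{t=0+}=\xi\rho-\frac12\int(\psi-\varphi)\rho_2. \label{eq:tangent}\ee
\end{lemma}
\begin{proof}
A unique Gibbs measure is translation invariant and has a trivial tail field \cite{Pr76}, so it is mixing.

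By convexity, the left-hand side of \eqref{eq:tangent} is the limit of the derivatives of the finite-volume pressures along some sequence $t_j\downarrow0$, $L_j\to\infty$. These derivatives are given by the right-hand side, with the finite-volume correlation functions averaged over the box.

Shift the $j$th gas by a uniform random point of its box. The correlation functions are bounded by powers of a common constant, so a subsequence converges locally. Changing the potential by $\eta$ in $L^1$ changes $e_\omega(x)$ by $O(\eta)$ in mean, uniformly in $j$. We may thus approximate the potentials by a fixed one of bounded support and pass to the limit in \eqref{eq:gnz}. The limit is a Gibbs measure for $(\varphi,\mu)$, so it is $\nu$. The averaged correlation functions are bounded and converge weakly to those of $\nu$, which gives \eqref{eq:tangent}.
\end{proof}

Fix $r\in(1,c)$ and $\theta\in(0,1/4)$ with $r\cos2\pi\theta>1$. Let $\mathcal{F}$ be the set of even, non-negative $\varphi\in L^1$ with $\int\varphi=1$ that vanish unless $\dist(x_1,\mathbb{Z}+\frac12)\leq\theta$. Here $x_1$ is the first coordinate. The set $\mathcal{F}$ is closed and convex, and its members have $C\leq1$. Put:
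\[ G(\varphi,\mu)=\Pi(\varphi,\mu)-\mu r,\qquad G_0(\rho)=\rho-\rho\log\rho-\tfrac12\rho^2. \]

Apply Jensen's inequality with the Poisson process of intensity $n(x)=r(1+s\cos2\pi x_1)$. This bounds $\log\Xi$ below by $\int n(\mu+1-\log n)-\frac12\iint\varphi(x-y)n(x)n(y)$, with the integrals taken over the box. On the support of $\varphi$, we have $\cos2\pi x_1\leq-\cos2\pi\theta$. Hence, on all of $\mathcal{F}\times\R$:
\be G\geq G_0(r)+\tfrac14rs^2(r\cos2\pi\theta-1)-O(s^4)\geq G_0(r)+\gamma, \label{eq:modulated}\ee
for a small fixed $s$ and some $\gamma>0$.

Let $\eta>0$ be small. The function $G$ is continuous and bounded below on a complete metric space. Ekeland's principle \cite{E74} therefore provides $(\varphi,\mu)\in\mathcal{F}\times\R$ such that:
\be G(\psi,\mu')\geq G(\varphi,\mu)-\eta\big(\|\psi-\varphi\|_1+|\mu'-\mu|\big)\qquad\text{on }\mathcal{F}\times\R. \label{eq:ekeland}\ee
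Varying $\mu'$ shows that $\rho_-(e^\mu)\leq r+\eta<c$. It remains to show that the Gibbs measure for $(\varphi,\mu)$ is not unique.

Suppose that it is. By \eqref{eq:tangent} and \eqref{eq:ekeland}, we have $|\rho-r|\leq\eta$ and:
\[ \int\psi\rho_2\leq\int\varphi\rho_2+4\eta\qquad\text{for all }\psi\in\mathcal{F}. \]
Let $\psi$ be the symmetrised density of the difference of two independent uniform points, one in $[0,\theta]^d$ and one in its translate by $(k+\frac12,0,\dots,0)$, where $k\in\mathbb{N}$. Then $\psi\in\mathcal{F}$, and mixing gives $\int\psi\rho_2\to\rho^2$ as $k\to\infty$. Thus $\int\varphi\rho_2\geq\rho^2-4\eta$.

Next we use convexity and \eqref{eq:tangent} with $\psi=0$ and $\xi=\log\rho-\mu$:
\[ \rho=\Pi(0,\log\rho)\geq\Pi(\varphi,\mu)+(\log\rho-\mu)\rho+\tfrac12\rho^2-2\eta. \]
It follows that $G(\varphi,\mu)\leq G_0(\rho)+(2+|\mu|)\eta$. Finally, $\rho=e^\mu\,\E e_\omega(0)$, so Jensen's inequality gives $\log\rho\leq\mu\leq\log\rho+\rho$. Hence $\mu$ stays bounded as $\eta\to0$, and $G(\varphi,\mu)\leq G_0(r)+O(\eta)$. For small $\eta$ this contradicts \eqref{eq:modulated}, and Theorem \ref{thm:optimal} is proved.

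\section{Outlook and Conclusions}

The weighted two-connected graphs determine the pressure of every repulsive gas up to density $1/C$, and no phase transition occurs before that density. For the uniqueness of the Gibbs measure, the constant cannot be raised in any dimension. The reason for the value $1$ is combinatorial: on average, a Kempe chain has at least one boundary edge for each vertex other than its root.

The results concern continuation along the real axis, and they do not improve the known radius of convergence of \eqref{eq:virial}. The width $\delta(\kappa)$ given by the proof is very small, and it would be useful to know its true order as $\kappa\uparrow1$. The potentials of Theorem \ref{thm:optimal} are integrable, but they need not have finite range or rotational symmetry. For hard spheres, the count in Lemma \ref{lem:second} discards the edges that close cycles in a chain. Retaining them is a natural way to look for bounds adapted to a given potential.

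\end{document}
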